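\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sd}{\mathbb{S}^{d-1}}
\newcommand{\Hd}{\mathcal{H}^{d-1}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Co}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\mres}{\mathbin{\llcorner}}

\begin{document}

\title[$BD$-ellipticity and lower semicontinuity on $GSBD^p$]{$BD$-ellipticity and lower semicontinuity on $GSBD^p$ in arbitrary dimension}
\author{Claude}
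\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $BD$-ellipticity is necessary and sufficient for the lower semicontinuity of surface energies on $GSBD^p$, in every dimension and for every $p>1$. This characterization was previously known on the subspace of piecewise rigid functions, for bounded densities. Our densities are uniformly continuous and satisfy a two-sided growth condition in the jump opening. Examples show that neither hypothesis can be dropped. The main tool is a piecewise Korn inequality in arbitrary dimension: every $GSBD^p$ function is uniformly close, in terms of its strain, to a piecewise rigid function whose jump set lies in the original one up to a set of small measure.
\end{abstract}
\maketitle

\section{Introduction}

Variational models for fracture in linearized elasticity couple a bulk energy, depending on the strain $e(u)$ of a displacement $u\colon\Omega\to\R^d$, with a surface energy
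\begin{equation}\label{eq:F}
\F(u,\Omega)=\int_{J_u\cap\Omega}f(u^+,u^-,\nu_u)\dd\Hd .
\end{equation}
Here $J_u$ is the jump set, $\nu_u$ its normal, and $u^\pm$ are the one-sided traces. The natural energy space is {\sc Dal Maso}'s $GSBD^p(\Omega)$ \cite{DM}. To apply the direct method, one has to know for which densities $f$ the functional $\F$ is lower semicontinuous on this space.

\textbf{Background:} When the full gradient is controlled, the answer is classical. {\sc Ambrosio and Braides} \cite{AB} characterized lower semicontinuity on piecewise constant functions by $BV$-ellipticity, and {\sc Ambrosio} \cite{Amb} carried this over to $SBV$. The link between the two results is the coarea formula. It replaces a function with small gradient by a uniformly close piecewise constant function, while adding little to the jump set.

In the linearized setting, {\sc Friedrich, Perugini, and Solombrino} \cite{FPS} introduced \emph{$BD$-ellipticity}. For bounded and uniformly continuous $f$, they proved that it characterizes lower semicontinuity on the space $PR(\Omega)$ of piecewise rigid functions \cite[Theorem 2.2]{FPS}. Since no coarea formula is available, they left the characterization on $GSBD^p$ open. On that space they treated symmetric jointly convex densities and coercive symmetric biconvex densities. Earlier sufficient conditions are found in \cite{BCD,DMOT}, a nonautonomous extension in \cite{DS}, and a comparison of these notions for $1$-homogeneous densities in \cite{EKM}.

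In the plane, the coarea formula has a substitute in the piecewise Korn inequality of {\sc Friedrich} \cite{Fr} and its refinement by {\sc Friedrich and Solombrino} \cite{FS}. It was used in \cite{FPS2} to identify $\Gamma$-limits for $d=2$, $p\ge2$, and densities that do not depend on the traces. To our knowledge, no such inequality was available for $d\ge3$, and the sufficiency of $BD$-ellipticity on $GSBD^p$ had not been established in any dimension.

\textbf{Setting of the paper:} We work with arbitrary $d\ge2$ and $1<p<\infty$. As in \cite{FPS}, we consider sequences converging in measure along which $\|e(u_k)\|_{L^p}$ and $\Hd(J_{u_k})$ stay bounded. The density is uniformly continuous in the traces, and $1+f$ is comparable to $1+\phi(|u^+-u^-|)$ for a nondecreasing subadditive function $\phi$. This includes bounded densities as well as cohesive densities of power or linear growth.

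\textbf{Results of the paper:} Theorem \ref{thm:main} states that, in this setting, $\F$ is lower semicontinuous on $GSBD^p(\Omega)$ if and only if $f$ is $BD$-elliptic. Along sequences bounded in $L^\infty$, it is enough that $f$ be continuous and $BD$-elliptic. For general sequences, the equivalence fails if either uniform continuity or the growth condition is omitted, see Examples \ref{ex:1} and \ref{ex:2}. The second example also answers negatively the question from \cite[Section 5]{FPS} of whether all symmetric biconvex densities are lower semicontinuous on $GSBD^p$.

The proof rests on Theorem \ref{thm:korn}, a piecewise Korn inequality in any dimension. The difficulty is that the jump set may have structure at arbitrarily many scales. We deal with this by looking at straight lines. Call a cube \emph{trapped} if most lines through it hit $J_u$ nearby on both sides. Each interval of a line between consecutive points of $J_u$ contributes essentially to one scale only. Hence the perimeters of the trapped cubes, summed over \emph{all} scales, are bounded by a multiple of $\Hd(J_u)$. A cube that is not trapped is joined to a larger cube by many segments missing $J_u$, and so the two carry almost the same rigid motion. Thus the rigid motions of the trapped cubes suffice to describe $u$. Pigeonhole arguments then produce a partition whose interfaces lie essentially in $J_u$.

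The local input is the Korn inequality for small jump sets of {\sc Cagnetti, Chambolle, and Scardia} \cite{CCS}. The use of segments that avoid the jump set is familiar from \cite{CCF}. Our count of trapped cubes is in the spirit of the integral-geometric argument of {\sc Cheeger, Kleiner, and Naor} \cite{CKN}, and the merging of nearby rigid motions has a planar counterpart in \cite{FS}.

Two limitations should be noted. We use $p>1$ to sum errors over dyadic scales, and we do not settle the case of merely equi-integrable strains. Moreover, Theorem \ref{thm:korn} controls the gradient in $L^1$ only.

\textbf{Organization of the paper and notation:} In Section \ref{sec:lsc} we state the results and deduce the characterization from the Korn inequality. The latter is proved in Section \ref{sec:korn}, independently of this deduction. Section \ref{sec:ex} contains the counterexamples.

The set $\Omega\subset\R^d$ is open, bounded, and Lipschitz. For a measurable set $E$ we write $|E|$ for its Lebesgue measure, $E^{(1)}$ for its points of density one, $\partial^*E$ for its essential boundary, and $\Per(E)=\Hd(\partial^*E)$. Inclusions involving jump sets or essential boundaries are meant up to $\Hd$-null sets. We write $[u]=u^+-u^-$, and $[x,y]$ for the segment from $x$ to $y$. Finally, $Q^\nu_1$ is an open unit cube centered at $0$ with two faces orthogonal to $\nu\in\Sd$.

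\section{$BD$-ellipticity and lower semicontinuity on $GSBD^p$}\label{sec:lsc}

\subsection{Definitions}

\textbf{Function spaces:} A \emph{rigid motion} is a map $a(x)=Ax+b$ with $A^T=-A$. The space $PR(\Omega)$ consists of the functions $\sum_ka_k\chi_{P_k}$, where the $a_k$ are rigid motions and $(P_k)_k$ is a Caccioppoli partition of $\Omega$. The space $GSBD^p(\Omega)$ consists of those $u\in GSBD(\Omega)$ for which the measure
\[
\sigma_u:=\Hd\mres J_u+|e(u)|^p\mathcal L^d
\]
is finite. Such functions have an approximate gradient $\nabla u$ almost everywhere \cite{CCS}, and $PR(\Omega)$ is the subset on which $e(u)=0$ \cite{CGP,Fr}. We will use four standard facts.

\smallskip
\noindent(F1) \emph{Slicing} \cite[Theorems 8.1 and 9.1]{DM}. Let $u\in GSBD^p(\Omega)$ and $\xi\in\Sd$. On almost every line parallel to $\xi$, the function $\langle u,\xi\rangle$ is locally $SBV$, with derivative $\langle e(u)\xi,\xi\rangle$. It jumps only at points of $J_u$, where its one-sided limits are $\langle u^\pm,\xi\rangle$. By the area formula, for Borel functions $g\ge0$,
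\[
\int_{\xi^\perp}\sum_{z\in J_u\cap(y+\R\xi)}g(z)\dd\Hd(y)=\int_{J_u}g\,|\langle\nu_u,\xi\rangle|\dd\Hd .
\]

\noindent(F2) \emph{Restriction.} If $E$ has finite perimeter, then $u\chi_E\in GSBD^p$, $e(u\chi_E)=e(u)\chi_E$, and $J_{u\chi_E}\subset(J_u\cap E^{(1)})\cup\partial^*E$. Likewise, extending $u$ by zero adds at most $\partial\Omega$ to its jump set.

\smallskip
\noindent(F3) \emph{Partitions} \cite[Section 5.11]{EG}, \cite[Section 4.4]{AFP}. A set $E$ with $\Hd(\partial^*E)<\infty$ has finite perimeter. If $v=\sum_ka_k\chi_{P_k}\in PR(\Omega)$ is written with distinct $a_k$, then $J_v=\Omega\cap\bigcup_k\partial^*P_k$. Moreover, $\Hd$-a.e.\ point belongs to at most two of the sets $\partial^*P_k$. Consequently, let $(D_k)_k$ be a countable partition and $v_k\in PR$, and suppose that a set $\Sigma$ with $\Hd(\Sigma)<\infty$ contains all $\partial^*D_k$ and all $J_{v_k}$. Then $v=\sum_kv_k\chi_{D_k}$ belongs to $PR$, and $J_v\subset\Sigma$.

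\smallskip
\noindent(F4) \emph{Polynomials.} Let $D$ be a ball, a cube, or a product of two equal balls, and let $G\subset D$ with $|G|\ge\delta|D|$. Then $\sup_D|q|\le C(d,\delta)\sup_G|q|$ for all polynomials $q$ of degree at most two. This follows by scaling and compactness.

\smallskip
\textbf{$BD$-ellipticity:} A \emph{density} is a Borel function $f\colon\R^d\times\R^d\times\Sd\to[0,\infty)$ with $f(i,j,\nu)=f(j,i,-\nu)$. Let $u_{i,j,\nu}(x)$ be equal to $i$ if $\langle x,\nu\rangle>0$, and to $j$ otherwise.

\begin{definition}[\cite{FPS}]
A density $f$ is \emph{$BD$-elliptic} if $\F(v,Q_1^\nu)\ge f(i,j,\nu)$ for all $i\ne j$, all $\nu\in\Sd$, and all $v\in PR(Q_1^\nu)$ with $\{v\ne u_{i,j,\nu}\}\subset\subset Q_1^\nu$.
\end{definition}

Let $X$ be $PR(\Omega)$ or $GSBD^p(\Omega)$. We say that $\F$ is \emph{lower semicontinuous on $X$} if $\F(u,\Omega)\le\liminf_k\F(u_k,\Omega)$ whenever $u_k,u\in X$ and
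\begin{equation}\label{eq:conv}
u_k\to u\ \text{ in measure},\qquad\sup\nolimits_k\sigma_{u_k}(\Omega)<\infty .
\end{equation}

\subsection{Characterization of lower semicontinuity}

We consider two hypotheses. The first is the uniform continuity assumed in \cite{FPS}: there is a nondecreasing function $\omega$ with $\omega(0^+)=0$ such that
\begin{equation}\label{eq:uc}
|f(i,j,\nu)-f(i',j',\nu)|\le\omega(|i-i'|+|j-j'|).
\end{equation}
The second is that, for some $c\ge1$ and some nondecreasing subadditive $\phi\colon[0,\infty)\to[0,\infty)$ with $\phi(0)=0$,
\begin{equation}\label{eq:growth}
\phi(|i-j|)-c\le f(i,j,\nu)\le c\big(1+\phi(|i-j|)\big).
\end{equation}
Bounded densities correspond to $\phi=0$.

\begin{theorem}[Characterization of lower semicontinuity]\label{thm:main}
Let $d\ge2$ and $1<p<\infty$. For a continuous density $f$ satisfying \eqref{eq:uc} and \eqref{eq:growth}, the following are equivalent:
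\begin{itemize}
\item[(a)] $f$ is $BD$-elliptic;
\item[(b)] $\F$ is lower semicontinuous on $PR(\Omega)$;
\item[(c)] $\F$ is lower semicontinuous on $GSBD^p(\Omega)$.
\end{itemize}
Moreover, if $f$ is any continuous $BD$-elliptic density, then $\F$ is lower semicontinuous along sequences in $GSBD^p(\Omega)$ which satisfy \eqref{eq:conv} and are bounded in $L^\infty$.
\end{theorem}

The role of the coarea formula is taken by the following result, which is proved in Section \ref{sec:korn}.

\begin{theorem}[Piecewise Korn inequality]\label{thm:korn}
Let $d\ge2$, $1<p<\infty$, and $\theta>0$. There is $C_\theta=C(\theta,p,\Omega)$ such that for every $u\in GSBD^p(\Omega)$, with $M:=1+\Hd(J_u)$, there exists $v\in PR(\Omega)$ satisfying
\begin{gather*}
\Hd(J_v\setminus J_u)\le\theta M,\\
M\|u-v\|_{L^\infty(\Omega)}+\|\nabla u-\nabla v\|_{L^1(\Omega)}\le C_\theta\|e(u)\|_{L^p(\Omega)} .
\end{gather*}
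\end{theorem}

We first apply it to sequences converging to a flat interface.

\begin{proposition}[Flat interfaces]\label{prop:flat}
Let $f$ be a continuous $BD$-elliptic density, let $B=B_{1/2}(0)$, and let $w=u_{i,j,\nu}$ with $i\ne j$. Let $u_k\in GSBD^p(B)$ satisfy $u_k\to w$ in measure, $\|e(u_k)\|_{L^p}\to0$, and $\sup_k\Hd(J_{u_k})<\infty$. Assume either \eqref{eq:uc} and \eqref{eq:growth}, or that $\sup_k\|u_k\|_{L^\infty}<\infty$. Then
\[
\F(w,B)\le\liminf_{k\to\infty}\F(u_k,B).
\]
\end{proposition}

\begin{proof}
We may assume that $\F(u_k,B)$ has a finite limit. If $(u_k)_k$ is bounded in $L^\infty$, all functions constructed below take values in a fixed compact set, on which \eqref{eq:uc} holds and \eqref{eq:growth} holds with $\phi=0$. Thus the same proof covers both cases.

\noindent\emph{Step 1: Passage to piecewise rigid functions.} Let $u\in GSBD^p(B)$ and $v\in PR(B)$ with $\|u-v\|_{L^\infty}\le\tau\le1$. At $\Hd$-a.e.\ point of $J_u\cap J_v$, the normals can be chosen equal, and $|u^\pm-v^\pm|\le\tau$. At $\Hd$-a.e.\ point of $J_v\setminus J_u$, the function $u$ has an approximate limit (Lemma \ref{lem:cont} below), so $|[v]|\le2$. Therefore,
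\begin{equation}\label{eq:compare}
\F(v,B)\le\F(u,B)+\omega(2\tau)\Hd(J_u)+c(1+\phi(2))\Hd(J_v\setminus J_u).
\end{equation}
Apply Theorem \ref{thm:korn} to $u_k$, with $\theta_k\to0$ so slowly that $C_{\theta_k}\|e(u_k)\|_{L^p}\to0$. By \eqref{eq:compare}, we obtain $v_k\in PR(B)$ with
\begin{equation}\label{eq:vk}
\begin{gathered}
v_k\to w\text{ in measure},\qquad\sup\nolimits_k\Hd(J_{v_k})<\infty,\\
\F(v_k,B)\le\F(u_k,B)+o(1).
\end{gathered}
\end{equation}

\noindent\emph{Step 2: We may assume that $|\{v_k\ne w\}|\to0$.} Write $v_k=\sum_ha_h\chi_{P_h}$ with distinct $a_h$. Then $\sum_h\Per(P_h)\le C$ uniformly in $k$. Fix $\beta>0$. By the isoperimetric inequality, the pieces with $|P_h|<\beta$ have total volume at most $C\beta^{1/d}$.

Choose $\eps_k\to0$ with $|\{|v_k-w|>\eps_k\}|\le\eps_k$. If $\eps_k\le\beta/2$ and $|P_h|\ge\beta$, there is $b\in\{i,j\}$ such that $|a_h-b|\le\eps_k$ on a set of measure at least $\beta/4$. By (F4), $\sup_B|a_h-b|\le C_\beta\eps_k$. On each such piece we replace $a_h$ by $b$, and we let $\beta=\beta_k\to0$ so slowly that $\eps_k\le\beta_k/2$ for large $k$ and $C_{\beta_k}\eps_k\to0$.

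This modification is uniformly small and does not enlarge the jump set. Hence \eqref{eq:vk} persists, by \eqref{eq:compare}. Now $v_k\in\{i,j\}$ outside a set of vanishing measure, and $v_k\to w$ in measure. The claim follows.

\noindent\emph{Step 3: Control of large values.} Set $z_k=v_k-w\in PR(B)$ and $E_k=\{z_k\ne0\}$. We show that
\begin{equation}\label{eq:large}
\int_{E_k}\big(1+\phi(|z_k|)\big)\dd x\to0 .
\end{equation}
By \eqref{eq:growth} and \eqref{eq:vk}, the measures $\lambda_k=\phi(|[z_k]|)\Hd\mres J_{z_k}$ have bounded mass. By (F1) and the subadditivity of $\phi$, for a.e.\ $(x,y)\in B\times(B\setminus E_k)$,
\[
\phi\Big(\Big|\Big\langle z_k(x),\frac{x-y}{|x-y|}\Big\rangle\Big|\Big)\le\sum_{\zeta\in[x,y]\cap J_{z_k}}\phi(|[z_k](\zeta)|).
\]
There is an integer $n=n(d)$ such that, for each $x$, the argument of $\phi$ on the left is at least $|z_k(x)|/n$ for all $y\in B$ outside a set of measure $|B|/4$. Also, $\phi(t)\le n\phi(t/n)$, and $|E_k|\le|B|/4$ for large $k$. We integrate in $y$ and apply the area formula to the radial projection with center $x$. This gives, for a.e.\ $x\in B$,
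\[
\phi(|z_k(x)|)\le C\int|x-\zeta|^{1-d}\dd\lambda_k(\zeta).
\]
Since $\int_{E_k}|x-\zeta|^{1-d}\dd x\le C|E_k|^{1/d}$, we obtain \eqref{eq:large}.

\noindent\emph{Step 4: Conclusion.} Fix $\rho<1/2$. By \eqref{eq:large} and Fubini's theorem, there are $r_k\in(\rho,1/2)$ such that $v_k$ agrees with its approximate limit at $\Hd$-a.e.\ point of $\partial B_{r_k}$ and
\[
\int_{E_k\cap\partial B_{r_k}}\big(1+\phi(|z_k|)\big)\dd\Hd\to0 .
\]
The function equal to $v_k$ in $B_{r_k}$ and to $w$ in $Q_1^\nu\setminus B_{r_k}$ is admissible in the definition of $BD$-ellipticity. By \eqref{eq:growth}, its energy on $\partial B_{r_k}$ tends to zero. Hence $\F(w,B_{r_k})\le\F(v_k,B)+o(1)$. We conclude by \eqref{eq:vk}, letting first $k\to\infty$ and then $\rho\to1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Clearly, (c) implies (b).

\noindent\emph{Step 1: (b) implies (a).} This is the usual tiling argument, cf.\ \cite{AB,FPS}. Let $v$ be admissible for $(i,j,\nu)$, with finite energy. After a translation, $\rho Q_1^\nu\subset\Omega$ for some $\rho>0$. Tile $\rho Q_1^\nu\cap\nu^\perp$ by the mid-sections of $h^{d-1}$ cubes of side $\rho/h$. In each of these cubes, replace $u_{i,j,\nu}$ by a rescaled copy of $v$. The resulting $u_h\in PR(\Omega)$ converge to $u_{i,j,\nu}$ in the sense of \eqref{eq:conv}, and
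\[
\F(u_h,\Omega)=\F(u_{i,j,\nu},\Omega)+\rho^{d-1}\big(\F(v,Q_1^\nu)-f(i,j,\nu)\big).
\]
Thus (b) gives $\F(v,Q_1^\nu)\ge f(i,j,\nu)$.

\noindent\emph{Step 2: (a) implies (c) and the last assertion.} We use the blow-up method \cite{FM}. Let \eqref{eq:conv} hold. Passing to a subsequence, we may assume that $\F(u_k,\Omega)$ has a finite limit and that
\[
\mu_k:=f(u_k^+,u_k^-,\nu_{u_k})\Hd\mres J_{u_k}\overset{*}{\rightharpoonup}\mu,\qquad\sigma_{u_k}\overset{*}{\rightharpoonup}\lambda\qquad\text{in }\Omega .
\]
Let $g$ be the Radon--Nikod\'ym derivative of $\mu$ with respect to $\Hd\mres J_u$. It suffices to prove that $g\ge f(u^+,u^-,\nu_u)$ holds $\Hd$-a.e.\ on $J_u$.

Let $B=B_{1/2}(0)$ and $\gamma=\Hd(B\cap e_1^\perp)$. For $\Hd$-a.e.\ $x_0\in J_u$, as $r\to0$,
\[
r^{1-d}\mu(x_0+rB)\to\gamma g(x_0),\qquad r^{1-d}\lambda(x_0+rB)=O(1),
\]
and $u(x_0+r\,\cdot)$ converges in measure to $w=u_{u^+(x_0),u^-(x_0),\nu_u(x_0)}$. Choose $r_h\to0$ such that $\mu+\lambda$ does not charge $x_0+r_h\partial B$. If $k_h\to\infty$ fast enough, the functions $w_h=u_{k_h}(x_0+r_h\,\cdot)$ converge to $w$ in measure on $B$ and satisfy
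\[
\F(w_h,B)\to\gamma g(x_0),\qquad\Hd(J_{w_h}\cap B)\le C,\qquad\int_B|e(w_h)|^p\dd x\le Cr_h^{p-1}.
\]
Proposition \ref{prop:flat} yields $\gamma g(x_0)\ge\F(w,B)=\gamma f(u^+(x_0),u^-(x_0),\nu_u(x_0))$.
\end{proof}

\begin{corollary}[Suprema]\label{cor:sup}
Let a density $f$ be the supremum of countably many continuous $BD$-elliptic densities $f_n$, each satisfying \eqref{eq:uc} and \eqref{eq:growth}. Then $\F$ is lower semicontinuous on $GSBD^p(\Omega)$.
\end{corollary}

\begin{proof}
Repeat Step 2 above, applying Proposition \ref{prop:flat} to each $f_n\le f$.
\end{proof}

Symmetric jointly convex densities are suprema of this kind, by the proof of \cite[Theorem 3.4]{FPS}, so Corollary \ref{cor:sup} contains \cite[Theorem 5.1]{FPS}. Theorem \ref{thm:main} also applies to the $BD$-elliptic envelopes of \cite[Theorem 2.8]{FPS}. It further covers the densities $g(i-j)$ with $g$ even, uniformly continuous, and $\sup g\le2\inf g$, which are $BD$-elliptic by \cite[Subsection 4.5]{FPS}.

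\begin{corollary}[Existence of minimizers]
Let $f$ be as in Corollary \ref{cor:sup}, with $\inf f>0$. Let $W$ be a finite convex function with $W(F)\ge c|F|^p$ for some $c>0$, and let $\Psi\colon[0,\infty)\to[0,\infty)$ be continuous, increasing, and unbounded. Then $\int_\Omega(W(e(u))+\Psi(|u|))\dd x+\F(u,\Omega)$ attains its minimum on $GSBD^p(\Omega)$.
\end{corollary}

\begin{proof}
By \cite[Theorem 11.3]{DM}, a minimizing sequence has a subsequence which satisfies \eqref{eq:conv} and whose strains converge weakly in $L^p$ to the strain of the limit. The three terms are lower semicontinuous by convexity, Fatou's lemma, and Corollary \ref{cor:sup}, respectively.
\end{proof}

\section{A piecewise Korn inequality in arbitrary dimension}\label{sec:korn}

This section is devoted to Theorem \ref{thm:korn}. We set $\alpha=1-1/p>0$. Cubes have sides parallel to the axes, dyadic cubes are half-open, and $\ell(Q)$ is the side length of $Q$. Let $\U$ be the class of $u\in GSBD^p(\R^d)$ vanishing outside $[0,1)^d$. For $u\in\U$ we write
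\[
\sigma=\sigma_u,\qquad m=m(u)=\sigma_u(\R^d).
\]
If $m=0$, then $u=0$ by (F1) and all statements below are trivial. We therefore assume $m>0$. Constants may depend on $d$ and $p$ without mention, but never on $u$.

\subsection{Local estimates}

We recall \cite[Theorem 1.1]{CCS}, rescaled and combined with the isoperimetric inequality.

\begin{theorem}[Korn inequality for small jump sets]
There is $C=C(d,p)$ with the following property. For every open cube $Q$ of side $\ell$ and every $u\in GSBD^p(Q)$, there are a set $V\subset Q$ and a rigid motion $a$ such that $|V|\le C\,\Hd(J_u)^{d/(d-1)}$ and
\[
\int_{Q\setminus V}\big(\ell^{-p}|u-a|^p+|\nabla u-\nabla a|^p\big)\dd x\le C\int_Q|e(u)|^p\dd x .
\]
\end{theorem}

Here $|V|\le\ell|V|^{(d-1)/d}\le C\ell\sigma(Q)$. We use Chebyshev's inequality and the identity $p-\alpha p=1$. For every cube $Q$ of side $\ell$, we obtain a rigid motion $a_Q$ and a set $F_Q\subset Q$ with
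\begin{equation}\label{eq:local}
|F_Q|\le c_0\ell\,\sigma(Q),\qquad|u-a_Q|+\ell|\nabla u-\nabla a_Q|\le\ell^\alpha\quad\text{on }Q\setminus F_Q,
\end{equation}
where $c_0=c_0(d,p)$. We call $Q$ \emph{good} if $|F_Q|\le|Q|/16$. If $Q$ is not good, we replace $F_Q$ by $Q$. Then \eqref{eq:local} remains true, after multiplying $c_0$ by $16$.

The standard density estimates \cite[Sections 2.3 and 2.4.3]{EG} give, for $\Hd$-a.e.\ $x$,
\begin{equation}\label{eq:density}
\limsup_{r\to0}r^{1-d}\sigma(B_r(x))\le C(d)\chi_{J_u}(x).
\end{equation}

\begin{lemma}[Approximate continuity]\label{lem:cont}
A function $u\in GSBD^p$ has a finite approximate limit $\tilde u(x)$ at $\Hd$-a.e.\ $x\notin J_u$.
\end{lemma}

\begin{proof}
Let $x\notin J_u$ satisfy \eqref{eq:density}, and let $Q_k$ be the cube with center $x$ and side $2^{-k}$. Then $|F_{Q_k}|/|Q_k|\to0$. For large $k$, we have $|a_{Q_k}-a_{Q_{k+1}}|\le2\cdot2^{-k\alpha}$ on half of $Q_{k+1}$. By (F4), $|a_{Q_k}-a_{Q_{k+1}}|\le C2^{-k\alpha}$ on $Q_k$. Hence $a_{Q_k}(x)$ converges to some $\tilde u(x)$, and $|\nabla a_{Q_k}|=O(2^{k(1-\alpha)})$. It follows that $\sup_{Q_k\setminus F_{Q_k}}|u-\tilde u(x)|\to0$.
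\end{proof}

\subsection{Trapped cubes and a covering by rigid motions}

\begin{proposition}[Covering]\label{prop:cover}
For every $\Lambda\ge1$ there is a power of two $K=K(\Lambda)$ with the following property. Let $u\in\U$ and
\[
Y=\{x\in\R^d\colon\sigma(B_r(x))\le\Lambda r^{d-1}\text{ for all }r>0\}.
\]
There are at most countably many closed cubes $S_1,S_2,\dots$, whose sides $\ell_k\le K$ are powers of two, rigid motions $a_1,a_2,\dots$, and a measurable index map $\kappa$ on $Y$ such that, with $S_0=\R^d$ and $a_0=0$,
\begin{itemize}
\item[(i)] $\sum_{k\ge1}\ell_k^{d-1}\le Km$;
\item[(ii)] $x\in S_{\kappa(x)}$ and $|u(x)-a_{\kappa(x)}(x)|\le K$ for a.e.\ $x\in Y$;
\item[(iii)] $\int_Y|\nabla u(x)-\nabla a_{\kappa(x)}|\dd x\le K(m+|\{u\ne0\}|)$.
\end{itemize}
\end{proposition}

In this subsection, constants $C$ may depend on $\Lambda$. Fix a power of two $N=N(\Lambda)$ with
\begin{equation}\label{eq:N}
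N\ge2\sqrt d,\qquad2c_0\Lambda(4N)^{d-1}\le\tfrac1{16}|B_1|N^d .
\end{equation}
A pair $(x,\xi)\in\R^d\times\Sd$ is \emph{$r$-trapped} if both $[x,x+r\xi]$ and $[x-r\xi,x]$ meet $J_u$. A dyadic cube $Q$ of side $\ell\le1$ is \emph{trapped} if the $N\ell$-trapped pairs make up at least half of the measure of $Q\times\Sd$. (These sets of pairs are analytic, hence measurable.) The proof of the proposition relies on the next two lemmas.

\begin{lemma}[Packing of trapped cubes]\label{lem:pack}
We have $\sum_{Q\text{ trapped}}\ell(Q)^{d-1}\le8N\Hd(J_u)$.
\end{lemma}

\begin{proof}
Fix $\xi$, and let $L$ be a line parallel to $\xi$ with $L\cap J_u$ finite. If $x\in L\setminus J_u$ and $(x,\xi)$ is $N\ell$-trapped, then $x$ lies in a component $I$ of $L\setminus J_u$ of length $|I|\le2N\ell$. There are at most $\#(L\cap J_u)$ bounded components. Summing over powers of two $\ell$, we get
\[
\sum_\ell\frac1\ell\,\mathcal H^1\big(\{x\in L\colon(x,\xi)\text{ is $N\ell$-trapped}\}\big)\le\sum_I\sum_{\ell\ge|I|/(2N)}\frac{|I|}\ell\le4N\,\#(L\cap J_u).
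\]
Integrate over all lines parallel to $\xi$, and average over $\xi\in\Sd$. By (F1), the right-hand side gives at most $4N\Hd(J_u)$. Each trapped cube $Q$ contributes at least $\ell(Q)^{d-1}/2$ to the left-hand side.
\end{proof}

\begin{lemma}[Passage to a larger cube]\label{lem:escape}
Let $x_0\in Y$, and let $Q\subset B_{2N\ell}(x_0)$ be a good dyadic cube of side $\ell\le1$ which is not trapped. Then there is a good dyadic cube $Q'\subset B:=B_{4N\ell}(x_0)$ of side $2\ell$ with
\[
\sup\nolimits_B|a_Q-a_{Q'}|+\ell|\nabla a_Q-\nabla a_{Q'}|\le C\ell^\alpha .
\]
\end{lemma}

\begin{proof}
Let $X=\{(x,y)\colon x\in Q,\ |y-x|<N\ell\}$, so that $|X|=|B_1|N^d\ell^{2d}$. For $(x,y)\in X$, the dyadic cube of side $2\ell$ containing $y$ lies in $B$.

Since $Q$ is not trapped, the symmetry $\xi\mapsto-\xi$ shows that $[x,x+N\ell\xi]$ misses $J_u$ for at least a quarter of the pairs $(x,\xi)\in Q\times\Sd$. By polar coordinates, the pairs $(x,y)\in X$ with $[x,y]\cap J_u=\emptyset$ have measure at least $|X|/4$. From these we remove three sets, each of measure at most $|X|/16$.

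First, we remove the pairs with $x\in F_Q$, using that $Q$ is good. Second, we remove the pairs with $y\in F$, where $F$ is the union of the sets $F_{Q'}$ over all dyadic cubes $Q'\subset B$ of side $2\ell$. Indeed, \eqref{eq:local}, $x_0\in Y$, and \eqref{eq:N} give
\[
|F|\le2c_0\ell\,\sigma(B)\le\tfrac1{16}|B_1|(N\ell)^d .
\]
Third, by Fubini's theorem and H\"older's inequality,
\[
\frac1{|X|}\int_X\int_{[x,y]}|e(u)|\dd\mathcal H^1\dd x\dd y\le\frac{N\ell}{|Q|}\int_B|e(u)|\dd x\le N\ell^{1-d}|B|^\alpha\sigma(B)^{1/p}\le C\ell^\alpha .
\]
So we may remove the pairs for which $\int_{[x,y]}|e(u)|\dd\mathcal H^1>16C\ell^\alpha$.

The remaining pairs have measure at least $|X|/16$, and $B$ contains at most $C$ dyadic cubes of side $2\ell$. Thus, for one such cube $Q'$, a set $G\subset(Q\setminus F_Q)\times(Q'\setminus F_{Q'})$ of remaining pairs has measure at least $\ell^{2d}/C$. In particular $F_{Q'}\ne Q'$, so $Q'$ is good. By (F1), $|\langle u(x)-u(y),x-y\rangle|\le C\ell^{1+\alpha}$ for a.e.\ $(x,y)\in G$. Together with \eqref{eq:local} and $\langle a_{Q'}(x)-a_{Q'}(y),x-y\rangle=0$, this yields
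\[
|\langle a_Q(x)-a_{Q'}(x),x-y\rangle|\le C\ell^{1+\alpha}\qquad\text{for a.e.\ }(x,y)\in G.
\]
By (F4), the bound extends to $B\times B$. Taking the supremum in $y$, we get $|a_Q-a_{Q'}|\le C\ell^\alpha$ on $B$. The gradient estimate follows because these maps are affine.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cover}]
Enumerate the good trapped cubes as $R_1,R_2,\dots$. Let $a_k=a_{R_k}$, and let $S_k$ be the closed cube concentric with $R_k$ of side $4N\ell(R_k)$. Then (i) follows from Lemma \ref{lem:pack}.

For a power of two $\ell\le1$, let $F^\ell$ be the union of the sets $F_Q$ over the dyadic cubes of side $\ell$. Then $|F^\ell|\le c_0\ell m$. Hence, for a.e.\ $x$, there is a largest such $\ell=:s(x)$ with $x\notin F^\ell$. Moreover,
\begin{equation}\label{eq:s}
|\{s=\ell\}|\le|F^{2\ell}|\le2c_0\ell m\qquad\text{for }\ell<1 .
\end{equation}

Let $x\in Y$ be such a point. The dyadic cube of side $s(x)$ containing $x$ is good, and the pointwise estimate in \eqref{eq:local} holds at $x$. Starting from this cube, apply Lemma \ref{lem:escape} with $x_0=x$ repeatedly, until we reach a good cube $R$ which is trapped or has side $2$. Then $R\subset B_{2N\ell(R)}(x)$. Since $0<\alpha<1$, summing the geometric series of errors gives
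\begin{equation}\label{eq:chain}
|u(x)-a_R(x)|\le C,\qquad|\nabla u(x)-\nabla a_R|\le Cs(x)^{\alpha-1}.
\end{equation}
If $R=R_k$ is trapped, then $x\in S_k$. If $\ell(R)=2$, then $u=0$ on at least three quarters of $R$. In this case $|a_R|\le2$ on half of $R$, and $|a_R(x)|+|\nabla a_R|\le C$ by (F4). So \eqref{eq:chain} holds with $a_0=0$ in place of $a_R$, after enlarging $C$.

Let $\kappa(x)$ be the least $k\ge0$ such that $x\in S_k$ and \eqref{eq:chain} holds with $a_k$ in place of $a_R$. This map is measurable and satisfies (ii). Almost everywhere on $Y\cap\{u=0\}$ we have $\nabla u=0$ and $\kappa=0$. By \eqref{eq:s}, the integral in (iii) is therefore at most $C|\{u\ne0\}|+Cm\sum_{\ell<1}\ell^\alpha$.
\end{proof}

\subsection{Construction of the partition}

We now prove the inequality outside an exceptional set of small perimeter.

\begin{proposition}[Partition with an exceptional set]\label{prop:part}
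For every $\eta>0$ there is $C_\eta$ with the following property. For each $u\in\U$ there are a set $Z$ with $|Z|<\infty$ and $\Per(Z)\le\eta m$, and a function $v\in PR(\R^d)$ with $J_v\subset J_u\cup\partial^*Z$, such that
\begin{equation}\label{eq:off}
|u-v|\le C_\eta\ \text{ a.e.\ on }\R^d\setminus Z,\qquad\int_{\R^d\setminus Z}|\nabla u-\nabla v|\dd x\le C_\eta\big(m+|\{u\ne0\}|\big).
\end{equation}
\end{proposition}

Let $\Co(E)$ be the infimum of $\sum_n\ell(Q_n)^{d-1}$ over all countable covers of $E$ by open cubes $Q_n$. This set function is countably subadditive. The next lemma uses that a nonzero skew-symmetric matrix has rank at least two.

\begin{lemma}[Level sets of rigid motions]\label{lem:shell}
Let $b$ be a rigid motion, $S$ a cube of side $\ell$, and $t>0$. Then, with $C=C(d)$,
\begin{gather}
\sum_{n\in\Z}\Co\big(\{x\in S\colon4^n\le|b(x)|\le4^{n+1}\}\big)\le C\ell^{d-1},\label{eq:shell}\\
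|\nabla b|\,\big|\{x\in S\colon|b(x)|\le t\}\big|\le Ct\ell^{d-1}.\label{eq:slab}
\end{gather}
\end{lemma}

\begin{proof}
Let $\rho$ be the operator norm of $\nabla b$. The oscillation of $|b|$ on $S$ is at most $\sqrt d\rho\ell$. So, among the indices with $4^{n+1}>\rho\ell$, at most $C$ give a nonempty set in \eqref{eq:shell}, and each of these contributes at most $\ell^{d-1}$. This settles the case $\rho=0$.

If $\rho>0$, there is a plane, invariant under $\nabla b$ together with its orthogonal complement, on which $\nabla b$ is $\rho$ times a rotation. Hence $|b(x)|\ge\rho\operatorname{dist}(x,A)$ for an affine subspace $A$ of dimension $d-2$. This implies \eqref{eq:slab}. For $t\le\rho\ell$, it also shows that $\{x\in S\colon|b(x)|\le t\}$ is covered by $C(\rho\ell/t)^{d-2}$ open cubes of side $t/\rho$. The terms of \eqref{eq:shell} with $4^{n+1}\le\rho\ell$ are thus bounded by $C\ell^{d-2}4^{n}/\rho$, and their sum is at most $C\ell^{d-1}$.
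\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:part}]
Set $\eps=\eta/(12d)$. In Steps 1--4 we single out five sets $Z_1,\dots,Z_5$ with $\Co(Z_n)\le\eps m$. The parameters $\Lambda$, $K$, $L$, $n_0$, and the upper bound on $t$ will depend only on $\eta$, $d$, and $p$.

\noindent\emph{Step 1: Reduction to finitely many cubes.} By Vitali's covering lemma, the set $Y$ of Proposition \ref{prop:cover} satisfies $\Co(\R^d\setminus Y)\le C(d)m/\Lambda$. Choose $\Lambda$ so that this is at most $\eps m$, and set $Z_1=\R^d\setminus Y$. Let $K$, $S_k$, $a_k$, and $\kappa$ be given by that proposition. By (i), we can discard all but finitely many indices $k\ge1$ so that the union $Z_2$ of the discarded $S_k$ satisfies $\Co(Z_2)\le\eps m$.

\noindent\emph{Step 2: Nested neighborhoods.} Let $L\ge dK/\eps$ be a power of two, and let $z$ be uniformly distributed in $[0,KL)^d$. The probability that $S_k$ meets a face of the cubic grid with vertices $z+L\ell_k\Z^d$ is at most $d/L$. By (i), we can fix $z$ such that the sum of $\ell_k^{d-1}$ over these $k$ is at most $\eps m$. Discard them, and let $Z_3$ be the union of the corresponding $S_k$.

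For every other $k\ge1$, let $T_k\supset S_k$ be the open cell of the grid $z+L\ell_k\Z^d$ containing $S_k$. Set $T_0=\R^d$. We number the remaining indices $k\ge1$ so that $\ell_k$ is nonincreasing. Since the grids are nested,
\begin{equation}\label{eq:nested}
h<k\quad\Longrightarrow\quad T_k\subset T_h\ \text{ or }\ T_k\cap\overline{T_h}=\emptyset .
\end{equation}

\noindent\emph{Step 3: Bounded depth.} For $k\ge1$, let $\delta(k)=\#\{1\le h<k\colon T_k\subset T_h\}$. Fix an integer $n_0\ge KL^{d-1}/\eps$. Since $\sum_{k\ge1}\ell(T_k)^{d-1}\le KL^{d-1}m$, there is $n_*\in\{1,\dots,n_0\}$ with
\[
\sum_{\delta(h)=n_*}\ell(T_h)^{d-1}\le\eps m .
\]
Let $Z_4$ be the union of these $T_h$. For a given $k$, the cubes $T_h\supset T_k$ with $1\le h\le k$ form a decreasing chain by \eqref{eq:nested}. Along this chain, $\delta$ takes the values $0,1,\dots,\delta(k)$. Hence $T_k\subset Z_4$ if $\delta(k)\ge n_*$, and we discard all such $k$.

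Let $I$ be the finite set of surviving indices, including $0$, and let
\[
\mathcal P=\{(h,k)\in I\times I\colon h<k,\ T_k\subset T_h\}.
\]
Each $k$ is the second entry of at most $n_0$ pairs. Therefore,
\begin{equation}\label{eq:pairs}
\sum_{(h,k)\in\mathcal P}\ell_k^{d-1}\le n_0Km .
\end{equation}

\noindent\emph{Step 4: Choice of a threshold.} For $n\in\Z$, let
\[
H_n=\bigcup_{(h,k)\in\mathcal P}\{x\in S_k\colon4^n\le|a_h(x)-a_k(x)|\le4^{n+1}\}.
\]
By \eqref{eq:shell} and \eqref{eq:pairs}, $\sum_n\Co(H_n)\le Cn_0Km$. Among the first $\lceil Cn_0K/\eps\rceil$ integers $n$ with $4^n>K$, there is one with $\Co(H_n)\le\eps m$. Set $t=4^n$ and $Z_5=H_n$. Then $K<t\le C_\eta$.

Let $Z\supset Z_1\cup\dots\cup Z_5$ be a union of open cubes $Q_n$ with $\sum_n\ell(Q_n)^{d-1}\le6\eps m$. The set $Z$ is open, $|Z|<\infty$, and $\Per(Z)\le12d\eps m=\eta m$. For a.e.\ $x\notin Z$, we have $x\in Y$ and $\kappa(x)\in I$.

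\noindent\emph{Step 5: The partition and its interfaces.} For $h\in I$, define
\[
A_h=\{x\in T_h\colon|u(x)-a_h(x)|<2t\},\qquad P_h=A_h\setminus\Big(Z\cup\bigcup_{h'\in I,\,h'<h}A_{h'}\Big).
\]
By (ii), a.e.\ $x\notin Z$ belongs to $A_{\kappa(x)}$. So the sets $P_h$ and $Z$ partition $\R^d$ up to a null set. Let $v=\sum_{h\in I}a_h\chi_{P_h}$. Then $|u-v|\le2t$ a.e.\ outside $Z$.

Let $x_0$ be a point at which $Z$ has density zero and $u$ has an approximate limit $\tilde u(x_0)$. We claim that one of the sets $P_h$ has density one at $x_0$. Since $I$ is finite, there is $k\in I$ such that $\{\kappa=k\}$ has positive upper density at $x_0$. As $S_k$ is closed, (ii) gives
\[
x_0\in S_k\subset T_k,\qquad|\tilde u(x_0)-a_k(x_0)|\le K<t .
\]
In particular, $A_k$ has density one at $x_0$.

Now let $h\in I$ with $h<k$. If $(h,k)\notin\mathcal P$, then $x_0\notin\overline{T_h}$ by \eqref{eq:nested}, and $A_h$ has density zero at $x_0$. If $(h,k)\in\mathcal P$, then $x_0\in T_h$. Since $Z$ is open, $x_0\notin Z\supset Z_5$, and so $|a_h(x_0)-a_k(x_0)|\notin[t,4t]$. Consequently, $|\tilde u(x_0)-a_h(x_0)|$ is either less than $2t$ or greater than $3t$. Thus every $A_h$ with $h\le k$ has density zero or one at $x_0$, and the claim follows.

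At points of $Z^{(1)}$, all $P_h$ have density zero. By the claim and Lemma \ref{lem:cont}, we conclude that $\partial^*P_h\subset J_u\cup\partial^*Z$ for all $h\in I$. By (F3), $v\in PR(\R^d)$ and $J_v\subset J_u\cup\partial^*Z$.

\noindent\emph{Step 6: The gradient estimate.} For a.e.\ $x\in P_h$ with $k:=\kappa(x)\ne h$, we have $(h,k)\in\mathcal P$, $x\in S_k$, and $|a_h(x)-a_k(x)|\le3t$. By \eqref{eq:slab} and \eqref{eq:pairs},
\[
\int_{\R^d\setminus Z}|\nabla v(x)-\nabla a_{\kappa(x)}|\dd x\le Ct\sum_{(h,k)\in\mathcal P}\ell_k^{d-1}\le C_\eta m .
\]
Together with (iii), this proves \eqref{eq:off}.
\end{proof}

\subsection{Removal of the exceptional set}

We would like to apply Proposition \ref{prop:part} again inside $Z$. However, a set of small perimeter may contain most of the mass of $\sigma$. To prevent this, we first cut $\R^d$ into regions on which $\sigma$ has bounded density.

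\begin{lemma}[Halving the energy]\label{lem:half}
For every $\theta\in(0,1/4)$ there is $C_\theta$ with the following property. For each $u\in\U$ there are a set $E$ with $|E|<\infty$, a Borel set $\Sigma$, and $v\in PR(\R^d)$ such that
\[
\Hd(\Sigma)\le\theta m,\qquad\partial^*E\subset\Sigma,\qquad J_v\subset J_u\cup\Sigma,\qquad m(u\chi_E)\le m/2,
\]
and \eqref{eq:off} holds with $E$ and $C_\theta$ in place of $Z$ and $C_\eta$.
\end{lemma}

\begin{proof}
\emph{Step 1: Regions of bounded density.} Let $\Lambda\ge4d/\theta$ be larger than a dimensional constant. Let $Y_n$ be the set of all $x$ such that $\sigma(Q)\le\Lambda\ell(Q)^{d-1}$ for every dyadic cube $Q\ni x$ of side at most $2^{-n}$. By \eqref{eq:density}, we can fix $n$ with $\sigma(\R^d\setminus Y_n)\le m/16$. The measure $\sigma'=\sigma\mres Y_n$ satisfies $\sigma'(Q)\le\Lambda\ell(Q)^{d-1}$ for all dyadic cubes of side at most $2^{-n}$.

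We go through the larger dyadic cubes in order of increasing size. Let $G(Q)$ be $Q$ minus the selected cubes strictly contained in $Q$, and \emph{select} $Q$ if $\sigma'(G(Q))>\Lambda\ell(Q)^{d-1}$. The sets $G(R)$, for $R$ selected, are pairwise disjoint. Hence $\sum_R\ell(R)^{d-1}\le m/\Lambda$, and only finitely many cubes are selected. Let $\mathcal G$ be the partition of $\R^d$ formed by these sets $G(R)$ and by $G_*=\R^d\setminus\bigcup_RR$. Its interfaces lie in $\Gamma=\bigcup_R\partial R$, and
\[
\Hd(\Gamma)\le2dm/\Lambda\le\theta m/2 .
\]

For all $G\in\mathcal G$ and all dyadic cubes $Q$, we have
\begin{equation}\label{eq:upper}
\sigma'(G\cap Q)\le2\Lambda\ell(Q)^{d-1}.
\end{equation}
Indeed, suppose that $G=G_*$, or that $G=G(R)$ and $Q\subsetneq R$. If $Q$ is selected, then $G\cap Q$ is empty. Otherwise $G\cap Q\subset G(Q)$, and \eqref{eq:upper} holds even without the factor $2$. If $G=G(R)$ and $Q\supset R$, we sum this bound over the $2^d$ children of $R$.

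It follows that, for every set $Z$ of finite measure and finite perimeter,
\begin{equation}\label{eq:box}
\sigma'(G\cap Z^{(1)})\le C(d)\Lambda\Per(Z).
\end{equation}
This is the usual boxing argument. Each $x\in Z^{(1)}$ is the center of a ball $B_r(x)$ in which $Z$ fills exactly half of the volume. The relative isoperimetric inequality gives $r^{d-1}\le C\Hd(\partial^*Z\cap B_r(x))$. Vitali's covering lemma and \eqref{eq:upper} then yield \eqref{eq:box}.

\noindent\emph{Step 2: Approximation in each region.} By (F2) and (F3),
\[
\sum_{G\in\mathcal G}m(u\chi_G)\le m+2\Hd(\Gamma)\le2m .
\]
Apply Proposition \ref{prop:part} to each $u\chi_G$, with $\eta\le\theta/4$ so small that $2C(d)\Lambda\eta\le1/16$. We obtain sets $Z_G$ and functions $v_G$. Define
\[
E=\bigcup_G(G\cap Z_G),\qquad v=\sum_Gv_G\chi_G,\qquad\Sigma=\Gamma\cup\bigcup_G\partial^*Z_G .
\]
Then $\Hd(\Sigma)\le\theta m/2+2\eta m\le\theta m$, $\partial^*E\subset\Sigma$, and $J_v\subset J_u\cup\Sigma$. The estimates \eqref{eq:off} follow by summation over $G$. Finally, $E^{(1)}\subset\Gamma\cup\bigcup_G(G\cap Z_G^{(1)})$. By \eqref{eq:box},
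\[
\sigma(E^{(1)})\le\Hd(\Gamma)+\sigma(\R^d\setminus Y_n)+2C(d)\Lambda\eta m\le m/4 .
\]
Hence (F2) gives $m(u\chi_E)\le\sigma(E^{(1)})+\Per(E)\le m/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:korn}]
We may assume $\theta<1/4$.

\noindent\emph{Step 1: Iteration.} We show that for each $u\in\U$ there is $v\in PR(\R^d)$ with
\begin{equation}\label{eq:unit}
\Hd(J_v\setminus J_u)\le2\theta m,\qquad\|u-v\|_{L^\infty}\le C_\theta,\qquad\|\nabla u-\nabla v\|_{L^1}\le C_\theta(m+1).
\end{equation}
Set $D_0=\R^d$. Given $D_k$, apply Lemma \ref{lem:half} to $u_k=u\chi_{D_k}$. We obtain $E_k$, $\Sigma_k$, and $v_k$, and we set $D_{k+1}=D_k\cap E_k$. Then
\[
m(u_k)\le2^{-k}m,\qquad\Per(E_k)\le\Hd(\Sigma_k)\le2^{-k}\theta m .
\]
By the isoperimetric inequality, $|D_k|\to0$ and $|\{u_{k+1}\ne0\}|\le\min\{1,|E_k|\}\le C2^{-k}m$. Define
\[
v=\sum_{k\ge0}v_k\chi_{D_k\setminus D_{k+1}} .
\]
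All the sets $\partial^*D_k$, $J_{u_k}$, and $J_{v_k}$ lie in $J_u\cup\bigcup_h\Sigma_h$. By (F3), $v\in PR(\R^d)$, and the first estimate in \eqref{eq:unit} holds. On $D_k\setminus D_{k+1}=D_k\setminus E_k$ we have $u=u_k$. So the other two estimates follow from \eqref{eq:off}, the last one by summation over $k$.

\noindent\emph{Step 2: Rescaling.} We may assume $\Omega\subset(0,1)^d$. We may also assume $e(u)\ne0$, since otherwise $u\in PR(\Omega)$ and we take $v=u$. Extend $u$ by zero. Let $n=\lceil\theta M\rceil\le2M$, and divide $[0,1)^d$ into $n^d$ cubes $q=x_q+[0,1/n)^d$. The interior faces of this subdivision have total area $d(n-1)\le d\theta M$.

Define $\beta>0$ by $\beta^pn^{1-p}\|e(u)\|_{L^p}^p=M$. Then $\beta\|e(u)\|_{L^p}\ge\theta^\alpha M$. The functions $u_q(y)=\beta u(x_q+y/n)\chi_{[0,1)^d}(y)$ belong to $\U$, and
\[
\sum_qm(u_q)\le n^{d-1}\big(\Hd(J_u\cap\Omega)+\Hd(\partial\Omega)\big)+2dn^d+n^{d-1}M\le C_\Omega n^{d-1}M,
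\]
with $C_\Omega$ independent of $\theta$. Let $v_q$ be given by Step 1, and set $v(x)=\beta^{-1}v_q(n(x-x_q))$ for $x\in q\cap\Omega$. Then $v\in PR(\Omega)$, and \eqref{eq:unit} gives
\begin{gather*}
\Hd(J_v\setminus J_u)\le(d+2C_\Omega)\theta M,\qquad\|u-v\|_{L^\infty(\Omega)}\le C_\theta/\beta,\\
\|\nabla u-\nabla v\|_{L^1(\Omega)}\le C_\theta\beta^{-1}n^{1-d}\big(C_\Omega n^{d-1}M+n^d\big)\le C_\theta(C_\Omega+2)M/\beta .
\end{gather*}
Since $M/\beta\le\theta^{-\alpha}\|e(u)\|_{L^p}$, the theorem follows after renaming $\theta$.
\end{proof}

\section{$BD$-elliptic, but not lower semicontinuous functionals}\label{sec:ex}

We close by showing that Theorem \ref{thm:main} fails if one of the hypotheses \eqref{eq:uc} and \eqref{eq:growth} is omitted.

\begin{example}[Lack of uniform continuity]\label{ex:1}
Let $\psi(t)=\sin(t^2)$ and
\[
f(i,j,\nu)=|\psi(i_1)-\psi(j_1)|\,|\nu_1| .
\]
This density is bounded and continuous. To see that it is $BD$-elliptic, let $v$ be admissible for $(i,j,\nu)$. By (F1), $\F(v,Q_1^\nu)$ is the integral, over the lines parallel to $e_1$, of the variation of the piecewise constant function $\psi(v_1)$. On each line, $v$ agrees with $u_{i,j,\nu}$ near $\partial Q^\nu_1$, and $u_{i,j,\nu}$ jumps at most once. Hence $\F(v,Q_1^\nu)\ge\F(u_{i,j,\nu},Q_1^\nu)=f(i,j,\nu)$.

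Now let $\Omega=(-1,1)^d$, $s_k=\sqrt{2\pi k}$, and $h_k=\sqrt{2\pi k+\pi/2}-s_k\to0$. Define
\[
u=\sqrt{\pi/2}\,e_1\chi_{\{x_1>0\}},\qquad u_k(x)=\begin{cases}(s_k+x_1)e_1&\text{if }0<x_1<h_k,\\u(x)&\text{otherwise}.\end{cases}
\]
Then $|e(u_k)|\le1$ and \eqref{eq:conv} holds. The function $\psi(\langle u_k,e_1\rangle)$ has no jumps, so $\F(u_k,\Omega)=0$. On the other hand, $\F(u,\Omega)=2^{d-1}$.
\end{example}

\begin{example}[Degenerate growth]\label{ex:2}
Let $d=2$ and
\[
f(i,j,\nu)=|\langle i-j,\nu\rangle|+\tfrac12|i_1-j_1|\,|\nu_1| .
\]
This density is Lipschitz in $(i,j)$ and has at most linear growth. It is symmetric biconvex, that is, a convex and positively $1$-homogeneous function of the symmetrized tensor product $(i-j)\odot\nu$.

To see that it is $BD$-elliptic, let $v$ be admissible for $(i,j,\nu)$ with finite energy. Then $[v]_1(\nu_v)_1$ and $[v]_2(\nu_v)_2$ are both integrable on $J_v$. Slicing in direction $e_h$ gives
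\[
\int_{J_v}[v]_h(\nu_v)_h\dd\mathcal H^1=(i_h-j_h)\nu_h,\qquad h=1,2 .
\]
The triangle inequality now yields $\F(v,Q_1^\nu)\ge f(i,j,\nu)$.

Now let $\Omega=(0,1)\times(-1,1)$ and
\[
u=e_2\chi_{\{x_2>0\}},\qquad u_k(x)=\begin{cases}-ke_1&\text{if }0<x_2<x_1/k,\\u(x)&\text{otherwise}.\end{cases}
\]
These functions are piecewise constant and satisfy \eqref{eq:conv}. On $\{x_2=0\}$, the jump of $u_k$ is parallel to $e_1$ and the normal is $e_2$, so the energy there vanishes. On $\{x_2=x_1/k\}$, the jump is $(k,1)$ and the normal is $(-1,k)/\sqrt{1+k^2}$, so only the second term of $f$ contributes. We find
\[
\F(u_k,\Omega)=\tfrac12<1=\F(u,\Omega).
\]
Thus $\F$ is not lower semicontinuous, even on $PR(\Omega)$.

The same sequence shows that the density $|\langle i-j,\nu\rangle|$ is not lower semicontinuous under \eqref{eq:conv}. It is listed as symmetric jointly convex in \cite[Subsection 4.1]{FPS}, but the linear vector fields used there are not bounded, as \cite[Definition 3.1]{FPS} requires.
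\end{example}

\end{document}
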